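\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CA}{\mathcal A}
\newcommand{\tA}{\tilde{\mathcal A}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\Ho}{\operatorname{H}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\QS}{\operatorname{QS}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Ham}{\operatorname{Ham}}

\begin{document}

\title[Non-resonant Fixed Points]{Non-resonant Fixed Points and Toric
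Rigidity of Hamiltonian Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a Hamiltonian diffeomorphism, with finitely many periodic
orbits, of a closed monotone symplectic manifold of dimension $2n$. We
prove that if one of these orbits is elliptic and non-resonant, then the
map is modeled on a rotation of a toric Fano manifold. Namely, some
iterate generates an $n$-dimensional torus in the spectral completion of
the Hamiltonian group, the moment polytope of this torus is Delzant, and
its vertices are exactly the non-resonant periodic points. In
particular, no periodic orbit is hyperbolic. No condition is imposed on
the quantum homology or the minimal Chern number.

We also show that one non-resonant non-elliptic orbit forces infinitely
many periodic orbits on $\CP^n$, and that one non-resonant elliptic orbit
does so on every other complex Grassmannian. The proofs rest on a
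crossing energy bound for partially hyperbolic orbits and on an
inequality for sums of spectral invariants, which comes from the
determinant of the quantum Steenrod square.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and the main result}

\subsection{Introduction}
Hamiltonian diffeomorphisms with finitely many periodic orbits are rare.
The basic examples are generic elements of Hamiltonian torus actions
with isolated fixed points, and the maps obtained from such actions by
the conjugation method, \cite{LRS}. One would like to know how closely an
arbitrary map with finitely many periodic orbits must resemble these
examples. In this paper we show that, on a monotone manifold, a single
non-resonant elliptic orbit is enough to recover the torus, its moment
polytope and its isotropy weights.

Our starting point is the theorem of Ginzburg and G\"urel, \cite{GG:hyp},
that a hyperbolic periodic orbit forces infinitely many periodic orbits
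on $\CP^n$ and on some other manifolds with large minimal Chern number
and a suitable relation in quantum homology. Two problems are raised
there. One is to lift the restrictions on the manifold. The other is to
replace ``hyperbolic'' by ``non-elliptic''.

The later results closest to ours are as follows. On $\CP^n$,
hyperbolicity was relaxed in \cite{GG:PR} to local maximality together
with non-vanishing of the local Floer homology. It was also shown there
that the iterates of a pseudo-rotation of $\CP^n$ accumulate at the
identity in the spectral norm. Shelukhin, \cite{Sh}, proved the
homological Hofer--Zehnder conjecture for monotone manifolds with
semisimple quantum homology; see \cite{AL,BX} for extensions. The
existence of a pseudo-rotation is now known to imply uniruledness in
general, \cite{BSWX}. Finally, pseudo-rotations with a non-resonant
elliptic point were introduced under the name ``toric'' by \c Cineli,
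Ginzburg and G\"urel, \cite{CGG:curves}, who used them to detect
non-vanishing quantum products. Banik, \cite{Ba}, deduced that a manifold
with such a map and with minimal Chern number at least $n+1$ has the
quantum homology of $\CP^n$. Our main theorem justifies the name
``toric'' on every monotone manifold.

\subsection{Main theorem}
Throughout the paper, $(M^{2n},\omega)$ is a closed, connected, strictly
monotone symplectic manifold with minimal Chern number $N$. Periodic
orbits are assumed to be contractible, homology is taken over
$\F=\Z_2$, and $\gamma$ is the spectral norm on $\Ham(M)$.

We call a periodic orbit \emph{non-resonant} if its Floquet multipliers
on the unit circle, listed with multiplicity, are
$e^{\pm2\pi i\theta_1},\dots,e^{\pm 2\pi i\theta_m}$, where
$1,\theta_1,\dots,\theta_m$ are rationally independent. The orbit is
elliptic when $m=n$ and hyperbolic when $m=0$. Almost every symplectic
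matrix is non-resonant.

\begin{Theorem}
\label{thm:main}
Assume that $\varphi\in\Ham(M)$ has finitely many periodic orbits and
that one of them is elliptic and non-resonant. Then, after replacing
$\varphi$ by an iterate, there exist a monotone toric manifold $X^{2n}$
and a topological generator $R$ of its torus with the following
properties.
\begin{itemize}
\item[(i)] The closure of $\{\varphi^k\}$ in the $\gamma$-completion of
$\Ham(M)$ is a torus of dimension $n$, and
$\gamma(\varphi^k)\leq Ck^{-1/n}$ for some $C$ and infinitely many $k$.
\item[(ii)] The non-resonant periodic points of $\varphi$ are in
bijection with the fixed points of $R$ on $X$, and the linearizations of
$\varphi$ and $R$ at corresponding points are symplectically conjugate.
In particular, $\varphi$ has no hyperbolic orbits.
\item[(iii)] Let $v_i$ be the primitive generators of the rays of the fan
of $X$. There are classes $D_i\in\Ho_{2n-2}(M)$ such that
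$\bigcap_{i\in I}D_i\neq0$ if and only if the $v_i$, $i\in I$, span a
cone of the fan. Furthermore, $\dim\Ho_j(M)\geq\dim\Ho_j(X)$ for all $j$.
If all periodic orbits are non-resonant, then equality holds and the
$D_i$ generate the ring $\Ho_*(M)$.
\end{itemize}
\end{Theorem}

Non-elliptic orbits are excluded in (ii) by the next result, which makes
no assumption on the number of periodic orbits.

\begin{Theorem}
\label{thm:nonell}
Assume that $\varphi\in\Ham(M)$ has a non-resonant fixed point which is
not elliptic. Then, for every $\eps>0$, we have
$\gamma(\varphi^k)\geq k^{-\eps}$ for all large $k$.
\end{Theorem}

\begin{Corollary}
\label{cor:inf}
A Hamiltonian diffeomorphism $\varphi$ of $M$ has infinitely many periodic
orbits in each of the following cases.
\begin{itemize}
\item[(a)] $\varphi$ has two non-resonant periodic orbits, of which one is
elliptic and the other is not.
\item[(b)] $M=\CP^n$ and $\varphi$ has a non-resonant non-elliptic
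periodic orbit.
\item[(c)] $\varphi$ has a non-resonant elliptic periodic orbit, and
either $M=\Gr(k,N)$ with $2\leq k\leq N-2$, or all $n$-fold products in
$\Ho^2(M;\Z_2)$ vanish.
\item[(d)] $M$ is the quadric of complex dimension $n\geq3$, all periodic
orbits of $\varphi$ are non-degenerate, and one of them is non-resonant.
\end{itemize}
\end{Corollary}

Part (b) solves the second problem from \cite{GG:hyp} on $\CP^n$ for
almost all linear types of the orbit. Part (a) solves both problems, in
the same sense, on all monotone manifolds when a non-resonant elliptic
orbit is present. Part (c) applies, for instance, to Fano hypersurfaces
of even degree and dimension $n\geq3$. It can be viewed as a global
Birkhoff--Lewis theorem, cf.\ \cite{Mo}, in which the topology of $M$
takes the place of the twist condition.

\subsection{Discussion}
The torus in Theorem \ref{thm:main} comes from Theorem \ref{thm:rigid},
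which establishes spectral recurrence under a weaker condition on the
elliptic orbit. That condition is satisfied by a generic element of any
Hamiltonian torus action with isolated fixed points. The proof uses the
zero-energy pair-of-pants curves of \cite{CGG:curves} and the
Smith-type argument of \cite{Sh}. Its new ingredient is the volume
inequality, Proposition \ref{prop:volume}. The classes $D_i$ are modeled
on the leading terms of Seidel elements, \cite{MT}.

Theorem \ref{thm:nonell} relies on a Lagrangian counterpart of the
crossing energy theorem of \cite{GG:hyp}. For other lower bounds on
$\gamma(\varphi^k)$ coming from invariant sets, see
\cite{CGG:generic,AS}; the latter paper also uses Lagrangian Floer
homology in short action intervals.

We do not know whether the elliptic orbit can be dispensed with in
Corollary \ref{cor:inf}(a), and so the problems from \cite{GG:hyp} are
not settled here in full. Theorem \ref{thm:main} does not rule out
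additional resonant orbits, and we do not claim that $M$ is
diffeomorphic to $X$.

\section{Preliminaries}

\subsection{Conventions and notation}
We use the sign conventions of \cite{GG:hyp}. Thus the Floer differential
decreases the action $\CA$, and a non-degenerate maximum with small
Hessian has Conley--Zehnder index $\mu=n$. We rescale $\omega$ so that
$[\omega]=2c_1$ on $\pi_2(M)$. Recapping then changes $\CA$, $\mu$ and
the mean index $\Delta$ by the same element of $2N\Z$. The
\emph{augmented action} $\tA=\CA-\Delta$ of \cite{GG:gaps} is independent
of the capping and homogeneous under iteration.

Let $\varphi=\varphi_H$, where $H$ is one-periodic in time. We write
$H^{\natural k}$ for the $k$th iteration of $H$; for $k<0$ one iterates
$-H_{-t}$. For a fixed point $y$, let $e^{2\pi i\theta_j(y)}$,
$1\leq j\leq m(y)$, be its multipliers of the first kind on the unit
circle, other than $1$, with multiplicity. The sign is chosen so that the
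angles are small and positive at a maximum with small Hessian. Set
\[
\sigma_y(k)=2\sum_j\{k\theta_j(y)\},
\]
where the braces denote the fractional part. We write $\|\cdot\|$ for the
distance to zero in a torus.

A map with finitely many periodic orbits is called \emph{reduced} if
every periodic orbit is an iterated one-periodic orbit and all
$\theta_j(y)$ are irrational. This can always be achieved by passing to
an iterate. For a reduced map, the persistence theorem for local Floer
homology, \cite{GG:loc}, has the following form. For each $y$ there is a
finite multiset $S(y)$ of non-negative integers such that, for all $k>0$,
the local Floer homology of $y^k$ has a basis labeled by $s\in S(y)$,
with indices $\mu$ given by
\begin{equation}
\label{eq:local}
\Delta-\mu+n=\sigma_y(k)+s\in[0,2n].
\end{equation}
(The shift of degree under iteration comes entirely from the
non-degenerate factor of the germ.) When $y$ is non-degenerate,
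$S(y)=\{n-m(y)\}$ and \eqref{eq:local} holds for all $k\neq0$.

\subsection{Floer and quantum homology}
\label{sec:floer}

\subsubsection{Levels}
A \emph{level} on a finite-dimensional $\F$-vector space is a function
$\ell$, real-valued except for $\ell(0)=-\infty$, with
$\ell(a+b)\leq\max\{\ell(a),\ell(b)\}$. A basis is \emph{orthogonal} if
the level of any sum of its elements is the largest of their levels. The
multiset of levels of an orthogonal basis is the \emph{spectrum} of
$\ell$, and its sum is the \emph{volume} $\vol(\ell)$. Levels extend to
exterior powers in the usual way, with
$\ell(a_1\wedge\dots\wedge a_r)\leq\sum\ell(a_i)$ and equality for
orthogonal vectors. We extend them to polynomials in a variable $h$ by
$\ell(\sum h^ia_i)=\max(i+\ell(a_i))$, and then to $\F(h)$.

Let $V$ be the quantum homology of $M$ with the Novikov variable set
equal to one. This is a commutative $\Z_{2N}$-graded algebra with unit
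$1=[M]$, of dimension $B=\dim\Ho_*(M)$. Note that $V$ is a finite set.
Let $\int\alpha$ be the coefficient of $[pt]$ in $\alpha$. Then
$\langle\alpha,\beta\rangle=\int\alpha\beta$ is the intersection pairing.
Let $f_0(\alpha)$ be the largest codimension of a non-zero component of
$\alpha\in V=\Ho_*(M)$. This is a level of volume $nB$, and
$f_0(\alpha)=0$ only for $\alpha=1$.

\subsubsection{Floer complexes}
Let $\varphi$ be reduced and $k\neq 0$. Denote by $C^k$ the Floer complex
of a small non-degenerate perturbation of $H^{\natural k}$, again with the
Novikov variable set equal to one. Its homology is $V$. To a generator
$z$ splitting off the orbit $y^k$ we assign the level
\begin{equation}
\label{eq:level}
\ell(z)=\CA(\bar y^k)-\mu(\bar z)+n\in k\tA(y)+[0,2n],
\end{equation}
where the cappings correspond to each other. The generators are declared
orthogonal. Using $\CA(\bar z)$ instead gives the \emph{unrounded} level
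$\ell'$, and $\ell$ is obtained from $\ell'$ by rounding to a fixed
discrete set invariant under integer shifts. Hence, for small
perturbations, the usual action estimates for the differential, the cap
product and the pair-of-pants product $C^k\otimes C^l\to C^{k+l}$ hold
without error terms:
\[
\ell(\p c)\leq\ell(c)+1,\qquad
\ell(\alpha\cap c)\leq f_0(\alpha)+\ell(c),\qquad
\ell(c*c')\leq\ell(c)+\ell(c').
\]
The same applies to the standard homotopies between these operations.
Different small perturbations give filtered homotopy equivalent
complexes, and we shrink the perturbations whenever necessary. The complex
$C^{-k}$ is dual to $C^k$, with $\ell(z^*)=2n-\ell(z)$.

The \emph{spectral invariant} $f_k(\alpha)$ is the least level of a cycle
in $C^k$ representing $\alpha$. For all $k$ and $l$ we have, see
\cite{EP},
\begin{gather}
\label{eq:triangle}
f_{k+l}(\alpha\beta)\leq f_k(\alpha)+f_l(\beta),\\
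\label{eq:duality}
f_{-k}(\beta)=\max\{2n-f_k(\alpha)\mid\langle\alpha,\beta\rangle\neq0\}.
\end{gather}
The norm $\gamma(\varphi^k)$ is the minimum of
$f_k(\zeta)+f_{-k}(\zeta^{-1})$ over the Seidel elements
$\zeta\in V^\times$, among which is $\zeta=1$.

A complex $C$ as above has a \emph{normal form}: an orthogonal basis
$\{a_i,u_j,v_j\}$ with $\p a_i=0$ and $\p u_j=v_j$; see \cite{UZ}. The
numbers $\ell(u_j)+1-\ell(v_j)\geq0$ are the bar lengths, and their sum
$\beta(C)$ is a filtered homotopy invariant. For $C^k$, the $a_i$ and the
ends of the bars of positive length correspond to a basis of the sum of
the local Floer homology groups. In particular, for $k>0$,
\begin{equation}
\label{eq:spectrum}
\beta(C^k)=0\ \Longrightarrow\
f_k\text{ has spectrum }\{k\tA(y)+\sigma_y(k)+s\}_{y,\ s\in S(y)}.
\end{equation}
Every bar of $C^k$ has length at most $\gamma(\varphi^k)$, \cite{KS}, and
$\beta(C^{2k})\geq2\beta(C^k)$, \cite{Sh}.

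Finally, since the periodic orbits are isolated, we have the
Lusternik--Schnirelmann inequality, \cite[Section 6]{GG:gaps}:
\begin{equation}
\label{eq:LS}
f_k(\alpha)<f_k(1)+f_0(\alpha)\quad\text{for }\alpha\neq0,1.
\end{equation}

\subsection{Equivariant operations}
\label{sec:equiv}
Suppose that $C^{2k}$ is defined by the second iteration of the
perturbation used for $C^k$. Seidel, \cite{Se}, constructed a differential
$\p_\eq=\p+O(h)$ on $C^{2k}[h]$ and an $\F[h]$-linear chain map
\[
\wp\colon\big((C^k\otimes C^k)[h],\ \p+h(1+\tau)\big)\to
\big(C^{2k}[h],\p_\eq\big),
\]
where $\tau$ interchanges the factors; see \cite{CGG:HZ,Sh} for the
monotone case. The map $\wp$ does not increase the level and equals the
pair-of-pants product modulo $h$, while $\p_\eq$ increases the level by
at most one. Moreover, up to terms of strictly lower unrounded level,
\begin{equation}
\label{eq:leading}
\wp(z\otimes z)=h^{i}z^2+\dots,\qquad \p_\eq w=h(w+w')+\dots.
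\end{equation}
Here $z$ is a generator of $C^k$, the exponent $i$ is determined by
$\ell'(h^iz^2)=2\ell'(z)$, and $w\neq w'$ are generators of $C^{2k}$
which differ by the half-period shift. The first formula is
\cite[Proposition 6.7]{Se}.

Seidel and Wilkins, \cite{SW}, associate to $\alpha\in V$ an
$\F[h]$-linear endomorphism $Q_\alpha$ of $V[h]$. It is the
$\Z_2$-equivariant count of spheres with input at $0$, output at $\infty$
and the constraint $\alpha$ at $\pm1$, for the involution $z\mapsto-z$.
They show that $\alpha\mapsto Q_\alpha$ is a unital ring homomorphism,
that $Q_\alpha$ is multiplication by $\alpha^2$ modulo $h$, and that
$\QS(\alpha)=Q_\alpha(1)$ is the quantum Steenrod square. The map
$z\mapsto1/z$ commutes with the involution, fixes $\pm1$ and interchanges
$0$ and $\infty$. Hence $Q_\alpha$ is self-adjoint.

\begin{Lemma}
\label{lemma:det}
Let $e\neq0$ be an idempotent and $\alpha_1,\dots,\alpha_r$ a basis of
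$eV$. Then
\[
\QS(\alpha_1)\wedge\dots\wedge\QS(\alpha_r)=p(h)\,\Omega(h),
\]
where $p\in\F[h]$ has degree $nr$, $\Omega\in(\bigwedge^rV)[h]$ and
$\Omega(0)=\alpha_1\wedge\dots\wedge\alpha_r$.
\end{Lemma}

\begin{proof}
The operator $Q_e$ is an orthogonal projection. Its image $W$ is thus a
free module on which the pairing is unimodular, and $W$ reduces to $eV$
modulo $h$. Let $\Omega$ generate $\bigwedge^rW$. Since
$\QS(\alpha_i)=Q_e\QS(\alpha_i)\in W$, the formula holds for some $p$, and
\[
p^2=\det\big\langle\QS(\alpha_i),\QS(\alpha_j)\big\rangle
=\det\Big(\int\QS(\alpha_i\alpha_j)\Big).
\]
If $\alpha$ has codimension $j$, then spheres of Chern number $c\geq0$
contribute to $\int\QS(\alpha)$ a multiple of $h^{2j-2n-2c}$. Together
with the classical formula for the square of a point, this shows that
$\int\QS(\alpha)=h^{2n}\int\alpha$ up to lower powers of $h$. The pairing
is non-degenerate on $eV$, and therefore $\deg p^2=2nr$.
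\end{proof}

\begin{Lemma}
\label{lemma:deficit}
If $e\neq0,1$ is an idempotent, then $eV$ has a basis
$e\alpha_1,\dots,e\alpha_r$ with $\alpha_i\in V$ and
$\sum f_0(\alpha_i)\leq nr-1$.
\end{Lemma}

\begin{proof}
Set $V_j=\{f_0\leq j\}$, $d_j=\dim eV_j$ and $d'_j=\dim(V_j\cap eV)$. Then
$d'_j\leq d_j$, while $d_0'=0$ and $d_0=1$. The orthogonal complement of
$eV_j$ in $eV$ is $V_{2n-1-j}\cap eV$, so that $d_j+d'_{2n-1-j}=r$. It
follows that $\sum_{j=0}^{2n-1}d_j>nr$. A basis adapted to the flag $eV_j$
can be written as required, with
$\sum f_0(\alpha_i)=\sum_{j=0}^{2n-1}(r-d_j)<nr$.
\end{proof}

\section{Non-elliptic fixed points}
\label{sec:nonell}

In this section we prove Theorem \ref{thm:nonell}. The constants $c$ and
$C$ below are positive, may change from line to line, and do not depend
on $k$ or $r$.

\subsection{Setting}
Let $y$ be a non-resonant fixed point with $m=m(y)<n$, and fix a large
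integer $d$. The map $\varphi$ has a formal invariant center manifold at
$y$. This manifold is symplectic and, by non-resonance, the restriction of
$\varphi$ to it has a formal Birkhoff normal form. Truncating generating
functions, we obtain Darboux coordinates $(z,w)\in\C^m\times\C^{n-m}$ and
a symplectic germ $\varphi_0$, with the same $d$-jet as $\varphi$, which
preserves the subspace $\{w=0\}$ and every function $|z_l|$ on it. Thus
\begin{equation}
\label{eq:nf}
w(\varphi_0(p))=Aw(p)+O\big(|p|\,|w(p)|\big),\qquad
|z_l(\varphi_0(p))|=|z_l(p)|+O\big(|w(p)|\big),
\end{equation}
where $A$ is hyperbolic. We may assume that $\Lambda=\R^{n-m}$ is
transverse to the stable and unstable subspaces of $A$.

Let $r>0$ be small and such that $2N/\pi r^2$ is an integer. Cutting off
the generating function of $\varphi^{-1}\varphi_0$, we obtain a Hamiltonian
diffeomorphism $\psi$ which is equal to $\varphi_0$ on the ball of radius
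$10nr$ and lies within Hofer distance $Cr^d$ of $\varphi$. Its flow
$\psi^t$ is generated by a one-periodic Hamiltonian which is $C^2$-bounded
uniformly in $r$. Consider the Lagrangian tori
\[
L_\pm=\big\{|z_l|=r,\ |w_j\mp\sqrt{-1}\,r|=r\text{ for all $l$ and $j$}\big\}.
\]
They touch along the $\psi$-invariant torus $T=\{|z_l|=r,\ w=0\}$, and an
arbitrarily small translation in $w_1$ makes them disjoint. By the choice
of $r$, the area of every sphere, and of every disk with boundary on
$L_\pm$, lies in $\pi r^2\Z$.

Set $U_\delta=\{|w|\leq\delta r,\ ||z_l|-r|\leq\delta r\}$. For large $k$,
hyperbolicity and transversality imply that every sequence
$w_0,\dots,w_k$ satisfies
\[
\sum|w_j|^2\leq C\Big(\sum|w_{j+1}-Aw_j|^2
+\operatorname{dist}(w_0,\Lambda)^2+\operatorname{dist}(w_k,\Lambda)^2\Big).
\]
On $L_\pm\cap U_{2\delta}$ we have
$\operatorname{dist}(w,\Lambda)\leq C\delta|w|$. Fix $\delta$ so small
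that the last two terms can then be absorbed in the left-hand side. For
small $r$, the error term in \eqref{eq:nf} can be absorbed as well. Thus,
for all $p_0,\dots,p_k\in U_{2\delta}$ with $p_0\in L_-$ and $p_k\in L_+$,
\begin{equation}
\label{eq:hyp}
\sum|w(p_j)|^2\leq C\sum|p_{j+1}-\psi(p_j)|^2.
\end{equation}
Let $\mathcal T$ be the family of chords $\psi^t(p)$, where $t\in[0,k]$
and $p\in T$. By \eqref{eq:hyp} and its linearization, $\mathcal T$ is an
isolated Morse--Bott component of the set of chords from $L_-$ to $L_+$.

Fix an almost complex structure compatible with $\omega$.

\begin{Proposition}[Crossing energy]
\label{prop:energy}
There is $c_0>0$ such that, for small $r$ and large $k$, the following
holds. Let $u\colon\R\times[0,k]\to M$ be a Floer strip for $\psi^t$ with
boundary on $L_-$ and $L_+$, which is asymptotic to $\mathcal T$ at one
end. If $E(u)\neq0$, then $E(u)>c_0r^2/\log k$.
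\end{Proposition}

\subsection{Proof of Proposition \ref{prop:energy}}
Assume that $E=E(u)\leq c_0r^2/\log k$ and that the end in question is
$s\to-\infty$; the other case is identical. We replace $u$ by the array
$p_{ij}=u(i,j)$, where $i\in\Z$ and $0\leq j\leq k$.

Let $e_{ij}^2$ be the energy of $u$ on the part of the strip where
$|s-i|\leq2$ and $|t-j|\leq2$. On this set, the map
$v=\psi^j(\psi^t)^{-1}u$ is holomorphic for a uniformly tame
$t$-dependent almost complex structure. The isoperimetric inequality
holds, with a uniform constant, for loops of length at most $cr$ and for
arcs of such length with both ends on the boundary Lagrangian; this is
seen by rescaling by $1/r$. Since $E$ is much smaller than $\pi r^2$, the
area of $v$ on a disk or half-disk bounded by such a short curve is the
local action of that curve. The standard length--area argument, cf.\
\cite[Chapter 4]{MS}, now bounds the energy on disks of radius $\rho$ by
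$C\rho^{c}e_{ij}^2$. By Morrey's lemma, the oscillation of $v$ on
$\{|s-i|\leq1,\ |t-j|\leq1\}$ is at most $Ce_{ij}$. In particular,
\begin{equation}
\label{eq:array}
\operatorname{dist}(p_{i+1,j},p_{ij})
+\operatorname{dist}(p_{i,j+1},\psi(p_{ij}))\leq Ce_{ij},
\qquad \sum e_{ij}^2\leq CE.
\end{equation}

We claim that all $p_{ij}$ lie in $U_\delta$. This is true for $i\ll0$.
Suppose that $i_0$ is the first value of $i$ for which it fails. When
$c_0$ is small, \eqref{eq:array} shows that $p_{ij}\in U_{2\delta}$ for
all $i\leq i_0$. Applying \eqref{eq:hyp} for each such $i$, we get
\begin{equation}
\label{eq:w}
\sum_{i\leq i_0}\sum_j|w(p_{ij})|^2\leq CE.
\end{equation}
Fix $l$ and set $g_{ij}=|z_l(p_{ij})|-r$, so that $g_{i0}=0$. By
\eqref{eq:nf}, \eqref{eq:array} and \eqref{eq:w}, the discrete Dirichlet
energy of $g$ on $\{i\leq i_0\}$ is at most $CE$. It follows that
\begin{equation}
\label{eq:log}
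|g_{ij}|^2\leq CE\log k\quad\text{for }i\leq i_0.
\end{equation}
Indeed, take nested lattice squares in $\{i\leq i_0\}$, of sides
$1,2,4,\dots$ up to $k$, around the given point. By the Poincar\'e
inequality, the means of $g$ on two consecutive shells differ by at most
a constant times the square root of the energy on their union. The mean
on the last shell is at most $C\sqrt E$, because $g_{i0}=0$. There are
$O(\log k)$ shells, and the Cauchy--Schwarz inequality gives
\eqref{eq:log}.

For small $c_0$, \eqref{eq:w} and \eqref{eq:log} contradict the choice of
$i_0$, and the claim follows. By the oscillation bound, $u(s,t)$ stays
within distance $C\delta r$ of $\psi^t(T)$. Since $\delta$ is small, $u$
can be deformed into $\mathcal T$ keeping the boundary conditions. The
action is constant along $\mathcal T$, and hence $E=0$. \qed

\subsection{Proof of Theorem \ref{thm:nonell}}
Set $\kappa=c_0r^2/(10\log k)$ and assume that $\gamma(\psi^k)<\kappa$.
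Normalize the action to vanish on a lift of $\mathcal T$. There is no
bubbling below the energy $\pi r^2$, so the Floer homology
$\HF^I(L_-,L_+;\psi^k)$ is defined for shorter action intervals $I$; see
\cite{Ch}. As in \cite{KS}, multiply by cycles in the Hamiltonian Floer
complexes of $\psi^{-k}$ and $\psi^k$ which realize the spectral norm.
This factors the natural map
\begin{equation}
\label{eq:shift}
\HF^{(-2\kappa,2\kappa)}(L_-,L_+;\psi^k)\to
\HF^{(-\kappa,3\kappa)}(L_-,L_+;\psi^k)
\end{equation}
through a filtered Floer homology group of $(L_-,L_+)$ for an arbitrarily
small Hamiltonian. Choose this Hamiltonian to separate the two tori. Then
\eqref{eq:shift} is zero.

On the other hand, after a small Morse perturbation, Proposition
\ref{prop:energy} and Gromov compactness show that the local complex of
$\mathcal T$ is a direct summand of both complexes in \eqref{eq:shift}.
The map is the identity on this summand, whose homology is
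$\Ho_*(T)\neq0$ by \cite{Po}. This contradiction proves that
$\gamma(\psi^k)\geq\kappa$. Therefore,
\[
\gamma(\varphi^k)\geq\frac{c_0r^2}{10\log k}-Ckr^d.
\]
It remains to take $r$ of order $k^{-\eps/3}$ and $d>3+3/\eps$. \qed

\section{Elliptic fixed points}
\label{sec:elliptic}

\subsection{Setting}
Let $\varphi$ be reduced. We call a fixed point $x$ \emph{definite} if
$m(x)=n$ and $\inf_{k\neq0}\sigma_x(k)=0$. A non-resonant elliptic point
is definite. Fix a definite point $x$, write $\sigma=\sigma_x$ and
$\theta=\theta(x)\in\T^n$, and add a constant to $H$ so that $\tA(x)=0$.
By recurrence, $\sigma(k)\to0$ along some sequence $k\to+\infty$ and along
some sequence $k\to-\infty$.

We do not perturb $H$ near $x$. Thus $x^k$ is a generator of $C^k$ of
level $\sigma(k)$. An \emph{$x$-chain} in $C^k$ is a chain of level
$\sigma(k)$ which contains $x^k$, and an \emph{$x$-cycle} is a closed
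$x$-chain.

\begin{Theorem}
\label{thm:rigid}
In this setting, the following holds.
\begin{itemize}
\item[(a)] For every $k\neq0$, the complex $C^k$ contains an $x$-cycle,
and the class $\zeta$ of any $x$-cycle satisfies $f_k(\zeta)=\sigma(k)$.
\item[(b)] We have $\beta(C^k)=0$ for all $k$, and $\tA(y)=0$ whenever
$S(y)\neq\emptyset$.
\item[(c)] When $\sigma(k)$ is small enough, $\zeta$ is invertible and
$f_{-k}(\zeta^{-1})\leq B\sigma(k)$.
\item[(d)] Let $\nu$ be the order of $V^\times$. Then
$f_{\nu k}(1)\leq C\|k\theta\|$ for all $k\in\Z$.
\end{itemize}
\end{Theorem}

\subsection{The volume inequality}
Fix $g>0$ smaller than all non-zero values of $|\tA(y)|$. For large $k>0$,
\eqref{eq:level} shows that the generators with $\tA(y)<0$ and those with
$\tA(y)\leq0$ span subcomplexes $C^k_{<0}\subset C^k_{\leq0}$. Set
\[
C_0^k=C^k_{\leq0}/C^k_{<0},\qquad U^k=\Ho(C_0^k).
\]
The space $U^k$ carries the induced level $\ell$, with values in $[0,2n]$
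on non-zero classes.

A chain of level less than $gk$ lies in $C^k_{\leq0}$, a chain of negative
level lies in $C^k_{<0}$, and $\ell\leq2n-gk$ on $C^k_{<0}$. Hence any
operation or homotopy which raises the level by a bounded amount descends
to $C_0^k$ once $k$ is large. This applies to the cap product, to
$\p_\eq$ and to $\wp$. In particular, $U^k$ is a $V$-module and every
$b\in U^k$ has a square $b^2\in U^{2k}$. It also applies to the
continuation maps between $C^k$ and $C^{k+1}$. Thus $\dim U^k$ is
independent of $k$ for $k\geq k_0$, where $k_0$ is a large constant.

The next lemma is a variant of the arguments in \cite{Sh,CGG:HZ}.

\begin{Lemma}
\label{lemma:short}
Let $k\geq k_0$. Then $\beta(C_0^k)=0$. Furthermore, there is an
$\F[h]$-linear map $\pi\colon C_0^{2k}[h]\to U^{2k}[h]$ which does not
increase the level, vanishes on the image of $\p_\eq$, and modulo $h$
sends every cycle to its class.
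\end{Lemma}

\begin{proof}
Choose the perturbation so that $\ell'$ separates the generators of
$C_0^k$, and take a normal form $\{a_i,u_j,v_j\}$ for $\ell'$. Consider
the chains
\[
\hat a_i=\wp(a_i\otimes a_i),\quad
\hat u_j=\wp(hu_j\otimes u_j+u_j\otimes v_j),\quad
\hat v_j=\wp(v_j\otimes v_j),
\]
together with $w$ and $\p_\eq w$ for one $w$ from each pair $w\neq w'$.
Then $\p_\eq\hat a_i=0$ and $\p_\eq\hat u_j=\hat v_j$. By
\eqref{eq:leading}, these chains have linearly independent leading terms.
They form a normal form of $C_0^{2k}\otimes\F(h)$ for $\ell'$, and hence
also for $\ell$. We have $\ell(\hat u_j)=2\ell(u_j)+1$,
$\ell(\hat v_j)=2\ell(v_j)$ and $\ell(\p_\eq w)=\ell(w)+1$. Thus the total
bar length of $\p_\eq$ is $2\beta(C_0^k)$, and its homology has dimension
$\dim U^k=\dim U^{2k}$. In particular, $\p_\eq$ and $\p$ have the same
rank $\rho$ on $C^{2k}_0$.

The total bar length of a differential of rank $\rho$ is $\rho$ minus the
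largest amount by which its $\rho$th exterior power raises the level. This
amount cannot increase when we set $h=0$. Therefore,
$\beta(C_0^{2k})\geq2\beta(C_0^k)$. Since
$\beta(C_0^k)\leq(2n+1)\sum_y|S(y)|$ for all $k\geq k_0$, we conclude that
$\beta(C_0^k)=0$.

Now let $\{a_i,u_j,v_j\}$ be a normal form of $C_0^{2k}$, so that
$\ell(v_j)=\ell(u_j)+1$. Replacing $v_j$ by $\p_\eq u_j$ is a
transformation $1+hY$ which does not increase the level. All generators
have level in $[0,2n]$, and hence $hY$ is nilpotent. Thus
$\{a_i,u_j,\p_\eq u_j\}$ is an orthogonal basis over $\F[h]$. Let $\pi$ be
the projection to the span of the $a_i$. The differential induced on this
quotient is zero because $\p_\eq$ has rank $\rho$.
\end{proof}

For $b\in U^k$, set $P(b)=\pi\wp(b\otimes b)$. This does not depend on the
cycle representing $b$, and $\ell(P(b))\leq2\ell(b)$.

\begin{Lemma}
\label{lemma:Phi}
For every $b\in U^k$ there is an $\F[h]$-linear map
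$\Phi\colon V[h]\to U^{2k}[h]$ such that, for all $\alpha\in V$,
\[
\Phi(\alpha)\equiv\alpha b^2 \pmod h\quad\text{and}\quad
\Phi(\QS(\alpha))=P(\alpha b).
\]
\end{Lemma}

\begin{proof}
We use the degeneration which proves $Q_\alpha Q_\beta=Q_{\alpha\beta}$ in
\cite{SW}, with one of the two spheres replaced by a pair of pants; cf.\
\cite{Wi}.

Recall the definition of $\wp$. Let $\Sigma\to\R\times S^1_k$ be the double
cover with one ramification point $z_0$, let $\tau$ be its covering
involution, and let $s\colon\Sigma\to\R$ be the projection. One chooses
Floer data on $\Sigma$ which depend on $v\in S^\infty$, are invariant under
$(v,z)\mapsto(-v,\tau z)$, and are independent of $v$ on the two input
ends. The coefficient of $h^i$ counts rigid pairs $(v,u)$. Here
$v\colon\R\to S^\infty$ is a parametrized gradient line of relative index
$i$, and $u$ solves the Floer equation whose data at $z$ are taken at
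$v(s(z))$.

Represent homology classes of $M$ by Morse cycles. Imposing the constraint
$\alpha$ at $z_0$ gives a chain map $\wp'$ with one more input. Set
$\Phi(\alpha)=\pi\wp'(b\otimes b\otimes\alpha)$. For $i=0$ this is the
pair-of-pants product with one constraint, which proves the first
identity.

Next, impose two Morse constraints at points $z$ and $\tau z$, and let $z$
move along a path from the first input end to $z_0$. This is a
$\tau$-invariant family of marked surfaces, and it gives a homotopy of
equivariant chain maps. We evaluate it on the cycle
$(\alpha\otimes b)^{\otimes2}$. At the first end of the path, a marked
cylinder breaks off at each input, and we obtain
$\wp((\alpha\cap b)\otimes(\alpha\cap b))$. At the other end, the two
marked points lie on a sphere attached at $z_0$, on which $\tau$ acts as a
half-turn. We equip this sphere with the data defining $\QS$, taken at
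$v(s(z_0))$.

In a second homotopy, we insert at the node a gradient segment in $M$ of
length $a\in[0,\infty)$, and we move the point at which $v$ is evaluated
for the sphere by $a$ towards the inputs. As $a\to\infty$, both the
segment and $v$ break. The count then factors as
$\wp'(b\otimes b\otimes\QS(\alpha))$.

Only moduli spaces of dimension at most one are involved. As in
\cite{Se,SW}, they are regular for generic data, and further sphere
bubbling has codimension two by monotonicity. The Hamiltonian connections
are flat up to arbitrarily small perturbations. Hence all these maps raise
the level of $b\otimes b$ by at most $4n$, which bounds the total
codimension of the constraints, and they descend to $C_0^{2k}[h]$.
Applying $\pi$ gives the second identity.
\end{proof}

\begin{Proposition}[Volume inequality]
\label{prop:volume}
Let $e\neq0$ be an idempotent and $b\in U^k$, where $k\geq k_0$. Assume
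that $\alpha\mapsto\alpha b^{2^i}$ is injective on $eV$ for all large $i$.
Then every basis $\alpha_1,\dots,\alpha_r$ of $eV$ satisfies
\[
\sum\ell(\alpha_jb)\geq nr.
\]
\end{Proposition}

\begin{proof}
Set $v(b)=\ell(\alpha_1b\wedge\dots\wedge\alpha_rb)$. This is independent
of the basis, and it suffices to show that $v(b)\geq nr$. Since
$\alpha b=0$ implies $\alpha b^2=0$, injectivity holds for all $i\geq0$.
Thus $v(b^{2^i})\geq0$. Choose the basis so that the $\alpha_jb$ are
orthogonal. By Lemmas \ref{lemma:det} and \ref{lemma:Phi},
\[
P(\alpha_1b)\wedge\dots\wedge P(\alpha_rb)=p(h)\,\Phi(\Omega),
\]
where $\Phi$ also denotes its exterior power. The left-hand side has level
at most $2v(b)$. The constant term of $\Phi(\Omega)$ is
$\alpha_1b^2\wedge\dots\wedge\alpha_rb^2$, so the right-hand side has level
at least $nr+v(b^2)$. Therefore,
\[
v(b^2)-nr\leq2\big(v(b)-nr\big).
\]
If $v(b)<nr$, then $v(b^{2^i})\to-\infty$, which is impossible.
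\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}

\subsubsection*{Step 1: Products of $x$-chains}
A solution which gives equality in one of the level estimates has energy
tending to zero with the size of the perturbation. By compactness, it
stays near a single orbit of $H$. If this orbit is $x$, where $H$ is
unperturbed, the energy is zero and the solution is the constant one along
$x$. Thus no trajectory to or from $x^k$ raises the level by exactly one,
and a change of perturbation takes $x$-chains to $x$-chains. Moreover,
\begin{equation}
\label{eq:product}
\sigma(k+l)=\sigma(k)+\sigma(l)\ \Longrightarrow\
\text{$c*c'$ is an $x$-chain}
\end{equation}
for all $x$-chains $c\in C^k$ and $c'\in C^l$. Indeed, the constant
solution then has index zero. By the energy identity for the linearized
flat connection, an element in the kernel of its linearized operator is
parallel, and hence zero. So the solution is regular. This is the argument
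of \cite{CGG:curves}, and it does not depend on the signs of $k$ and $l$.

\subsubsection*{Step 2: Proof of \textup{(a)}}
Let $l\geq k_0$. By Lemma \ref{lemma:short}, every boundary $v$ in $C_0^l$
has a primitive of level $\ell(v)-1$. In view of Step 1, this has two
consequences. First, no $x$-chain is a boundary in $C_0^l$. Second,
$\p x^l$ has a primitive in $C_0^l$ of level less than $\sigma(l)$. Adding
it to $x^l$, we obtain an $x$-chain $c_l\in C^l$ with
$\p c_l\in C^l_{<0}$.

Now let $k\neq0$, and suppose that an $x$-chain $c\in C^k$ equals $\p z$.
The level of $z$ is bounded in terms of $k$ alone. Choose $l\gg|k|$ with
$\sigma(l)$ so small that \eqref{eq:product} applies. Then
$c_l*z\in C^{k+l}_{\leq0}$ and $(\p c_l)*z\in C^{k+l}_{<0}$. Hence the
$x$-chain $c_l*c$ is a boundary in $C_0^{k+l}$, which is impossible.

Thus no $x$-chain in any $C^k$ is a boundary. In particular, an $x$-cycle
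is not homologous to a cycle of lower level. Furthermore, on the chains of
level at most $\sigma(-k)$ in $C^{-k}$, the coefficient of $x^{-k}$ is a
linear functional vanishing on boundaries. Extend it to a functional on
$C^{-k}$ vanishing on all boundaries. By duality, this functional is an
$x$-cycle in $C^k$.

\subsubsection*{Step 3: Invertibility}
Let $Z\subset V$ consist of the classes represented by $x$-cycles in $C^k$
with arbitrarily small $\sigma(k)$. By (a) and \eqref{eq:product}, $Z$ is
closed under products and $0\notin Z$. Since $V$ is finite, every
$x$-cycle with small enough $\sigma(k)$ represents an element of $Z$, and
every element of $Z$ has an idempotent power. Let $e\in Z$ be the product
of all idempotents in $Z$. We will show that $e=1$. This implies that all
elements of $Z$ are invertible.

For each sign, some idempotent $e'\in Z$ is represented by $x$-cycles along
a sequence $k\to\pm\infty$ with $\sigma(k)\to0$. As $ee'=e$, the same is
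true for $e$. In particular, $f_k(e)\leq1$ for some $k<-2/g$ and for some
$k>2/g$. Then \eqref{eq:triangle} gives
\begin{equation}
\label{eq:slow}
f_m(e)\leq g|m|/2+C\quad\text{for all }m\in\Z.
\end{equation}

Choose $x$-cycles $c\in C^k$ and $c'\in C^l$ representing $e$, with
$l\gg k>0$ and $\sigma(k)+\sigma(l)<1/B$. Let $b\in U^{k+l}$ be the class of
$c*c'$. We have $(1+e)\cap c=\p z$ for some $z\in C^k$, and
$z*c'\in C^{k+l}_{\leq0}$ because $l\gg k$. Therefore,
\[
eb=b\quad\text{and}\quad\ell(b)<1/B.
\]
Set $m=2^i(k+l)$. The class $b^{2^i}$ comes from a cycle in $C^m_{\leq0}$
representing $e$. If $\alpha b^{2^i}=0$ for some non-zero $\alpha\in eV$,
then $\alpha$ is represented in $C^m_{<0}$, and
\[
0\leq f_0(\alpha)\leq f_m(\alpha)+f_{-m}(e)\leq2n-gm+f_{-m}(e).
\]
For large $i$ this contradicts \eqref{eq:slow}. Thus Proposition
\ref{prop:volume} applies to $b$. If $e\neq1$, the basis from Lemma
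\ref{lemma:deficit} gives
\[
nr\leq\sum\ell(e\alpha_jb)=\sum\ell(\alpha_jb)\leq nr-1+r\ell(b)<nr.
\]
Hence $e=1$.

\subsubsection*{Step 4: Proof of \textup{(b)--(d)}}
By \eqref{eq:slow} and \eqref{eq:level}, $f_m(1)\leq2n$ for large $|m|$.
Thus $\gamma(\varphi^m)$ is bounded and, by \eqref{eq:triangle}, so is the
spectrum of $f_m$. It follows that $\beta(C^m)$ is bounded. Since it at
least doubles with $m$, it is zero. Now \eqref{eq:spectrum} proves (b).

By (b), the complexes $C^k_{<0}$ and $C^k/C^k_{\leq0}$ are acyclic. Hence
$(U^k,\ell)=(V,f_k)$ for large $k$, and Proposition \ref{prop:volume} with
$e=b=1$ shows that $\vol(f_k)\geq nB$. Applying this to $\varphi^{-1}$, we
get the same bound for large negative $k$.

Let $\sigma(k)$ be small, so that $|k|$ is large and $\zeta$ is invertible.
Include a given $\alpha\neq0$ in an $f_0$-orthogonal basis
$\alpha,\alpha_2,\dots,\alpha_B$. By \eqref{eq:triangle},
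\[
nB\leq f_k(\zeta\alpha)+\sum_{j\geq2}f_k(\zeta\alpha_j)
\leq f_k(\zeta\alpha)+nB-f_0(\alpha)+B\sigma(k).
\]
If $\langle\zeta\alpha,\zeta^{-1}\rangle\neq0$, then $f_0(\alpha)=2n$, and
so $2n-f_k(\zeta\alpha)\leq B\sigma(k)$. By \eqref{eq:duality}, this proves
(c).

Since $\zeta^\nu=1$, we get $f_{\pm\nu k}(1)\leq\nu B\sigma(k)$ whenever
$\sigma(k)$ is small. The Lie algebra of the closure of $\Z\theta$ meets the
open positive orthant. Hence, for $k\neq0$ with $\|k\theta\|$ small, there
is $l$ such that $\sigma(l)$ and $\sigma(k+l)$ are positive and at most
$C\|k\theta\|$. Now (d) follows from
$f_{\nu k}(1)\leq f_{\nu(k+l)}(1)+f_{-\nu l}(1)$. For the remaining $k$ it
holds because $f_m(1)$ is bounded. \qed

\section{Proof of the main theorem}

\subsection{Idea of the proof}
For a torus action, the spectral invariant of the fundamental class is,
near the identity, the support function of the moment polytope. Theorem
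\ref{thm:rigid} allows us to take this as the definition of the polytope.
When $\varphi^k$ is close to the identity, exactly one orbit has level
close to zero, just as a generic component of a moment map has exactly one
local maximum. So the cones on which the weights of the various orbits are
positive fit together into a fan. Repeating this argument at the lattice
points shows that the fan is smooth.

\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection*{Step 1: A continuous family of levels}
We may assume that $\varphi$ is reduced. Let $x$ be a non-resonant elliptic
fixed point, normalize $H$ by $\tA(x)=0$, and set
$\vartheta=\theta(x)\in\T^n$. Replace $\varphi$ by $\varphi^\nu$, keeping
$\vartheta$. By Theorem \ref{thm:rigid}(d) and \eqref{eq:triangle}, for
$\alpha\neq0$,
\begin{equation}
\label{eq:lip}
|f_k(\alpha)-f_l(\alpha)|\leq C\|(k-l)\vartheta\|,\qquad
\gamma(\varphi^k)\leq C\|k\vartheta\|.
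\end{equation}
Let $\Theta$ be the point of a torus whose coordinates are $\vartheta$ and
all the angles $\theta_j(y)$, and let $G$ be the closure of $\Z\Theta$.
After a further iteration, which multiplies $\Theta$ and $\vartheta$ by the
same integer, $G$ is connected. The coordinates $\theta_j(y)$ give non-zero
linear functionals $w_j^y$ on the Lie algebra $\mathfrak g$ of $G$. The map
\[
\rho=(w_1^x,\dots,w_n^x)\colon\mathfrak g\to\R^n
\]
is onto, and it is $\nu$ times the projection to the
$\vartheta$-coordinates. By \eqref{eq:lip}, there is a Lipschitz family of
levels $F_\xi$ on $V$, where $\xi\in\R^n$, such that $F_{\rho(\eta)}=f_k$
whenever $\exp\eta=k\Theta$. We have $F_0=f_0$ and
\begin{equation}
\label{eq:F}
F_{\xi+\xi'}(\alpha\beta)\leq F_\xi(\alpha)+F_{\xi'}(\beta).
\end{equation}
Call $\eta\in\mathfrak g$ \emph{generic} if no $w_j^y(\eta)$ is an integer.
By \eqref{eq:spectrum}, Theorem \ref{thm:rigid}(b) and continuity, the
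spectrum of $F_{\rho(\eta)}$ then consists of the numbers
\begin{equation}
\label{eq:Fspec}
2\sum_j\{w_j^y(\eta)\}+s,\quad\text{where $y$ is a fixed point and }
s\in S(y).
\end{equation}

\subsubsection*{Step 2: The fan}
Set $K_y=\{\eta\mid w_j^y(\eta)>0\text{ for all }j\}$ and
$\lambda_y=\sum_jw_j^y$. Call $y$ a \emph{vertex} if $0\in S(y)$ and
$K_y\neq\emptyset$. Every non-resonant elliptic point is a vertex.

Let $\eta$ be small and generic. Then $F_{\rho(\eta)}$ is within $1/4$ of
$f_0$. Hence its spectrum has exactly one element below $1/2$, namely
$F_{\rho(\eta)}(1)$. On the other hand, the numbers \eqref{eq:Fspec} are
\begin{equation}
\label{eq:small}
2\lambda_y(\eta)+2\#\{j\mid w_j^y(\eta)<0\}+s.
\end{equation}
Thus $\eta\in K_y$ for exactly one vertex $y$, and
$F_{\rho(\eta)}(1)=2\lambda_y(\eta)$. It follows that the cones $K_y$ of the
vertices are disjoint and have dense union, and that
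$F_\xi(1)=2\lambda(\xi)$ near zero for a continuous, positively homogeneous
function $\lambda$. By \eqref{eq:F}, $\lambda$ is convex. Therefore,
$\lambda\circ\rho$ is the maximum of the $\lambda_y$ over all vertices.

Distinct vertices have distinct functionals $\lambda_y$. Indeed, suppose
that $\lambda_y=\lambda_{y'}$, and choose $k>0$ such that
$k\Theta=\exp\eta$ with $\eta\in K_y$ small. By \eqref{eq:small}, $y'$
contributes to the spectrum of $f_k$ the value $f_k(1)+2i$ with $i\geq1$. A
class $\alpha$ with this value has $f_0(\alpha)=2i$, contrary to
\eqref{eq:LS}.

So the cones $K_y$ are exactly the open domains of linearity of
$\lambda\circ\rho$. Their closures then have the same maximal linear
subspace, the one on which all $\lambda_y$ agree. For $K_y$ this subspace is
$\bigcap_j\ker w_j^y$, and for $K_x$ it is $\ker\rho$. Hence, for every
vertex $y$, the functionals $w_j^y$ descend to $\R^n$ and span its dual. As
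$m(y)\leq n$, they form a basis. In particular, $y$ is a non-degenerate
definite point with $\tA(y)=0$, and Theorem \ref{thm:rigid} applies to it.
From now on we regard $w_j^y$ and $K_y$ as living on $\R^n$. The cones form
a complete simplicial fan, on which $\lambda$ is strictly convex, and
$\lambda>0$ away from zero.

\subsubsection*{Step 3: Smoothness}
For a vertex $y$, let $\Gamma_y$ be the lattice on which all $w_j^y$ are
integral, and let $v\in\Gamma_y$. Choose a lift $\tilde v\in\mathfrak g$ of
$v$ and a sequence of integers $k$ with $k\Theta\to\exp\tilde v$ and
$\sigma_y(k)\to0$. By Theorem \ref{thm:rigid}(c) and the finiteness of $V$,
there is an invertible class $\zeta_v$ with $F_v(\zeta_v)=0$ and
$F_{-v}(\zeta_v^{-1})\leq0$. By \eqref{eq:F},
\begin{equation}
\label{eq:period}
F_{v+\xi}(\zeta_v\alpha)=F_\xi(\alpha)\quad\text{for all $\xi$ and }\alpha.
\end{equation}

Let $y'$ be any vertex, and fix a generic $\eta$ with
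$\rho(\eta)\in K_{y'}$. By \eqref{eq:period}, the spectrum at
$\tilde v+t\eta$ contains a number tending to zero as $t\to0^+$. By
\eqref{eq:Fspec}, there is a point $y''$ with $0\in S(y'')$ such that all
$w_j^{y''}(\tilde v)$ are integers and all $w_j^{y''}(\eta)$ are positive.
Then $y''$ is a vertex whose cone meets $K_{y'}$, and so $y''=y'$. Thus
$v\in\Gamma_{y'}$.

We conclude that $\Gamma_y=\Gamma_x=\Z^n$ for all vertices. In other words,
the fan is smooth, and the basis dual to $w^y_1,\dots,w^y_n$ consists of the
primitive generators $v_i$ of $K_y$. In particular, $\lambda(v_i)=1$ for all
$i$. Hence the convex hull of the $\lambda_y$ is a monotone Delzant
polytope. Let $X$ be the corresponding toric manifold, with the action
oriented so that the isotropy weights are the $w_j^y$, and let
$R=\theta(x)\in\T^n$.

\subsubsection*{Step 4: Proof of \textup{(i)} and \textup{(ii)}}
By \eqref{eq:lip}, the map $k\vartheta\mapsto\varphi^k$ extends to a
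continuous homomorphism from $\T^n$ onto the closure of $\{\varphi^k\}$. For
small $\xi\neq0$, the sum $F_\xi(\zeta)+F_{-\xi}(\zeta^{-1})$ is greater than
$1$ when $\zeta\neq1$, and it equals $2\lambda(\xi)+2\lambda(-\xi)>0$ when
$\zeta=1$. So the kernel of this homomorphism is finite. The bound in (i)
follows from \eqref{eq:lip} and Dirichlet's theorem.

By (i) and Theorem \ref{thm:nonell}, every non-resonant fixed point is
elliptic, and hence a vertex. Conversely, a vertex $y$ has the angles
$\theta_j(y)=w_j^y(R)$. These are non-resonant, and they are the angles of
$R$ at the corresponding fixed point in $X$. This proves (ii).

\subsubsection*{Step 5: Proof of \textup{(iii)}}
By \eqref{eq:period}, $\zeta_v$ is the only class with $F_v=0$. Hence
$z(v)=\zeta_v^{-1}$ is a homomorphism $\Z^n\to V^\times$, and
\begin{equation}
\label{eq:z}
F_\xi(z(v))=F_{v+\xi}(1).
\end{equation}
By \eqref{eq:F}, $F_\xi(1)\leq2\lambda(\xi)$ for all $\xi$. Equality holds
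on each cube $\{0\leq w_j^y\leq1\}$. Indeed, let $\xi$ be an interior point
of the cube and $l$ a large integer. By continuity, we may assume that
$\xi/l=\rho(\eta)$ with $\exp\eta=k\Theta$. A $y$-cycle in $C^k$ has small
level, and so it represents $1$. By \eqref{eq:product}, its $l$th power is
again a $y$-cycle. Thus $F_\xi(1)=\sigma_y(lk)=2\lambda(\xi)$.

For a set of indices $I$, put $v_I=\sum_{i\in I}v_i$. If these $v_i$ span a
cone, then $f_0(z(v_I))=F_{v_I}(1)=2|I|$. Otherwise,
$f_0(z(v_I))\leq2\lambda(v_I)<2|I|$ by strict convexity. Let $D_i$ be the
component of $z(v_i)$ of codimension two. The component of $z(v_I)$ of
codimension $2|I|$ is $D_I=\bigcap_{i\in I}D_i$, and the first assertion of
(iii) follows.

Fix a small $\xi$ for which all $w_j^y(\xi)$ are non-zero and all
$\lambda_y(\xi)$ are distinct. For a vertex $y$, let $I(y)$ label the
generators of $K_y$ whose dual weights are negative on $\xi$. Then
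$v_{I(y)}+\xi$ lies in the cube of $y$, and \eqref{eq:z} gives
\[
F_\xi\big(z(v_{I(y)})\big)=2|I(y)|+2\lambda_y(\xi).
\]
These numbers are distinct. Hence any non-trivial sum of the classes
$z(v_{I(y)})$ with $|I(y)|=i$ has $F_\xi$ close to $2i$, and so has $f_0=2i$.
Thus the classes $D_{I(y)}$ are linearly independent. The number of vertices
with $|I(y)|=i$ is $\dim\Ho_{2n-2i}(X)$, which proves the inequality in
(iii). If all periodic orbits are non-resonant, then they are all vertices
by (ii). Their number is $B$ by \eqref{eq:Fspec}, and so the $D_{I(y)}$ form
a basis of $\Ho_*(M)$. \qed

\subsection{Proof of Corollary \ref{cor:inf}}
Arguing by contradiction, we may assume that $\varphi$ is reduced. Part (a)
is immediate from Theorem \ref{thm:main}(ii).

(b) On $\CP^n$ we have $\gamma\leq2n$ in our normalization, \cite{KS},
whereas $2N=2n+2$. Also, $\gamma(\varphi^k)$ is a difference of two actions of
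$H^{\natural k}$. Let $d$ be the number of fixed points. By Dirichlet's
theorem, for infinitely many $k$ all these actions are within $Ck^{-1/d}$ of
$2N\Z$. For large such $k$ we get $\gamma(\varphi^k)\leq2Ck^{-1/d}$, cf.\
\cite{GG:PR}. This contradicts Theorem \ref{thm:nonell}.

(c) By Theorem \ref{thm:main}(iii), some $n$-fold product in $\Ho^2(M)$ is
non-zero. Now let $M=\Gr(k,N)$ with $2\leq k\leq N/2$, and let $D$ generate
$\Ho_{2n-2}(M)$. The degree $D^n$ is odd only when $k=2$ and $N-1$ is a power
of two, \cite{Be}. Hence $n=2N-4$. As $\dim\Ho_2(X)\leq1$, we have $X=\CP^n$.
By its uniqueness, each class $z(v_i)$ is homogeneous for the
$\Z_{2N}$-grading, so that $z(v_i)=D$. Since $\sum v_i=0$, the $(n+1)$st
quantum power of $D$ is $1$. Thus $N$ divides $n+1=2N-3$, which is impossible
for $N\geq4$.

(d) Here $N=n$. Take a sequence $k\to\infty$ along which all mean indices of
$H^{\natural k}$ tend to zero modulo $2N$. For each $k$ there is a capped
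orbit $y^k$ of index $n$, and we may assume that $y$ does not depend on $k$.
By \eqref{eq:local}, the numbers $\sigma_y(k)+n-m(y)$ accumulate at $0$ or at
$2n$. Hence $m(y)=n$ and, since $\sigma_y(-k)=2n-\sigma_y(k)$, the point $y$
is definite. By Theorem \ref{thm:rigid}(d), Dirichlet's theorem and Theorem
\ref{thm:nonell}, the non-resonant orbit is elliptic. This contradicts (c),
because $\Ho^2(M)$ is generated by the hyperplane class and the quadric has
degree two. \qed

\end{document}
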